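\documentclass[12pt,a4paper]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{cite}
\usepackage{mathptmx}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\be}{\mathrm{e}}
\newcommand{\bi}{\mathrm{i}}
\newcommand{\bd}{\mathrm{d}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}

\begin{document}

{\raggedright\Large\bf
Topology of flat bands in non-periodic quantum graphs
with magnetic field and spin-orbit interaction\par}

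\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent {\bf Abstract.}
We prove that an isolated flat band of a planar quantum graph, or of a planar
tight-binding Hamiltonian of finite range, has zero Hall conductance and, under time
reversal symmetry, trivial Kane--Mele index. No periodicity or ergodicity is assumed.
In every even dimension $d\ge4$ the analogous statement, known for periodic
operators, turns out to be false: a non-periodic magnetic field can create an isolated
flat band with any non-zero Chern number.

\bigskip

\section{Introduction}

This paper deals with the infinitely degenerate eigenvalues, or flat bands, of quantum
graphs with a magnetic field and spin-orbit coupling. We ask whether such an eigenvalue
can be topologically non-trivial, as a Landau level is.

Flat bands are a characteristic feature of networks \cite{Ku,LAF}. At a special magnetic
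flux the whole spectrum of the $T_3$ lattice collapses into them \cite{VMD}, and the Rashba
interaction has a similar effect on some other graphs \cite{BGCR}. Pankrashkin \cite{P1}
developed a rigorous theory covering both interactions and found flat bands
produced by their joint action. Some flat bands, for example those caused by the
imbalance of two sublattices, persist when the fields are not periodic at all.

As points of the spectrum, flat bands look like Landau levels. A Landau level, however,
carries one quantum of Hall conductance. For this reason it has no orthonormal basis of uniformly
localized states, and it cannot be localized completely by weak disorder \cite{BES,GKS}.
Whether a flat band really means localization is therefore a topological question. The
same question arises in the search for lattice analogues of the fractional quantum Hall effect,
where one would like to have a band which is both exactly flat and non-trivial.

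For periodic operators the answer is known. Chen, Mazaheri, Seidel and Tang \cite{CMST}
proved that an isolated flat band of a periodic Hamiltonian of finite range has zero Chern
number. Dubail and Read \cite{DR} and Read \cite{Re} obtained the corresponding statements for all
dimensions and symmetry classes; see also \cite{BK}. Finite range is essential, since Gaussian hopping
is enough to produce a non-trivial flat band \cite{KM}. These no-go theorems rest
on the algebraic geometry of the Bloch bundle and give no information on disordered,
quasiperiodic or amorphous systems. Sathe and Roy \cite{SR} removed the periodicity
in two dimensions under the assumption that \emph{all} bands are flat. In that case the spectral
projections have finite range, which is not true for a single flat band. To our knowledge the
general case has remained open.

We settle this question for the Chern numbers in all even dimensions and for the Kane--Mele index
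in the plane. The answer depends on the dimension.
Section~\ref{sec-def} introduces the operators and the indices.
In section~\ref{sec-2d} we show that every isolated flat band of a planar network is trivial, whatever the
magnetic field, the spin-orbit coupling and the geometry are (theorem~\ref{thm-2d}). For tight-binding models we
also get a uniform lower bound on the width of a non-trivial band. The reason is a property of all non-trivial
exponentially decaying projections: they couple a disk of radius $\ell$ to its exterior
through at least $c\,\ell\log\ell$ independent channels (theorem~\ref{thm-rank}), while only $O(\ell)$ wires
cross the circle. The order $\ell\log\ell$ is optimal.
In section~\ref{sec-4d} we construct, for even $d\ge4$, Hamiltonians of finite range with
an isolated flat band of any non-zero Chern number (theorem~\ref{thm-4d}). They can be realized on a periodic equilateral
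quantum graph by a non-periodic magnetic field. So in these dimensions the known no-go theorem is
an effect of periodicity. The three-dimensional $\ZZ_2$ index is not covered by either
argument.

Several ingredients come from earlier work. The insertion of a flux is Laughlin's
argument \cite{La}; the use of half a flux quantum for the $\ZZ_2$ index is as in \cite{DS}, and the
resulting flow of the entanglement spectrum was studied in \cite{AHB}. Complex
fluxes were used, by algebraic methods, for commuting projector models in \cite{KF}, and subharmonicity
with respect to a complexified phase is a standard tool for quasiperiodic operators \cite{Av}. A conflict between chirality and
a different, entropic, form of the area law was found in \cite{LLMS}.
The construction of section~\ref{sec-4d} uses the view of a topological band as a
renormalization fixed point \cite{SM} and the observation that a hierarchical network can be laid out
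on a lattice \cite{BKE}.

\section{Flat bands and their indices}\label{sec-def}

\subsection{Tight-binding Hamiltonians and quantum graphs}

We work in Hilbert spaces of the form
\begin{equation}\label{eq-H}
\HH=\bigoplus_{x\in\ZZ^d}\HH_x,\qquad \dim\HH_x\le n,
\end{equation}
and write $X(x,y):\HH_y\to\HH_x$ for the blocks of an operator $X$. It has \emph{range} at most $R$ if $X(x,y)=0$ for $|x-y|>R$;
the image of $X$ is denoted by $\ran X$.
A \emph{tight-binding Hamiltonian} is a bounded self-adjoint operator of finite range.
Projections are always orthogonal; otherwise we speak of idempotents.
A projection $P$ is \emph{exponentially local} if, for some $C_0,\mu>0$,
\begin{equation}\label{eq-exp}
\|P(x,y)\|\le C_0\,\be^{-\mu|x-y|}.
\end{equation}
By $\chi_\ell$ we denote the multiplication by the indicator function of $\{|x|<\ell\}$.
The letters $c,C$ stand for positive constants which may change from line to line.

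A \emph{network} in dimension $d$ is a directed graph with bounded degrees, loops and multiple edges being allowed,
in which every vertex has a position in $\ZZ^d$. We require that boundedly many vertices share a position and
that the positions of adjacent vertices are at a distance at most $R$. For $d=2$ we call the network planar; crossings
of edges are permitted. Each edge $e$ is identified with
a segment $[0,l_e]$, where $0<\inf l_e\le\sup l_e<\infty$. The Hamiltonian $L$ is the self-adjoint operator in
$\bigoplus_e L^2([0,l_e],\CC^s)$, $s\in\{1,2\}$, given by the form
\begin{equation}\label{eq-form}
\sum_e\int_0^{l_e}\Big(|\bi f_e'+\mathcal A_ef_e|^2+V_e|f_e|^2\Big)\bd t+\sum_\alpha\epsilon(\alpha)|f(\alpha)|^2
\end{equation}
on the edgewise $H^1$ functions which are continuous at all vertices $\alpha$ and satisfy $\bi f'+\mathcal Af\in L^2$.
Here $\mathcal A_e$ are arbitrary continuous Hermitian matrix functions, the real potentials $V_e$ are uniformly bounded in
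$L^2$, and the real numbers $\epsilon(\alpha)$ are bounded. Since $\big||f|'\big|\le|\bi f'+\mathcal Af|$, the terms with $V$ and $\epsilon$
are infinitesimally form bounded with respect to the first one. The magnetic Rashba Hamiltonian of \cite{P1}
corresponds to $s=2$ and $\mathcal A_e=a_e+k_R\sigma_e$, with a scalar magnetic potential $a_e$ and a traceless matrix $\sigma_e$.

By an \emph{isolated flat band} we mean simply an isolated point of the spectrum.

\begin{prop}\label{prop-net}
The spectral projection $P$ of an isolated flat band $E$ of $L$ is an exponentially local projection in a
space of the form \eqref{eq-H}. If $d=2$, then
\begin{equation}\label{eq-area}
\rank\chi_\ell P(1-\chi_\ell)\le C\ell,\qquad \ell\ge1.
\end{equation}
\end{prop}

\begin{proof}
Assign each edge to the position of its initial vertex. The solutions of
$(\bi\,\bd/\bd t+\mathcal A_e)^2f+V_ef=Ef$ form a subspace of $L^2([0,l_e],\CC^s)$ of dimension $2s$. Let $\HH_x$ be the sum of these subspaces
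over the edges assigned to $x$. Then $\ran P\subset\HH$.

The bound \eqref{eq-exp} follows by the Combes--Thomas argument \cite{CT}. Let $F$ be a bounded real Lipschitz
function on the graph. The form of $\be^FL\be^{-F}$ differs from \eqref{eq-form} by a term whose
relative form norm tends to zero with $\|F'\|_\infty$. For small $\|F'\|_\infty$ the operators $\be^F(L-z)^{-1}\be^{-F}$ are therefore uniformly bounded
for $z$ on a small circle around $E$, and so is $\be^FP\be^{-F}$. Now take $F$ linear on the edges and equal to
$\mu\min(|z-y|,|x-y|)$ at the vertices with position $z$, where $\mu$ is small.

If $f\in\ran P$ vanishes on the edges assigned to the points within distance $2R$ from the circle $|x|=\ell$, then $\chi_\ell f$
satisfies all vertex conditions and belongs to $\ran P$. Hence $X:=(1-P)\chi_\ell P$ has rank $O(\ell)$. It remains to use the identity
\begin{equation}\label{eq-X}
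\chi_\ell P(1-\chi_\ell)=\chi_\ell\,(X-X^*)\,(1-\chi_\ell).\qedhere
\end{equation}
\end{proof}

\subsection{Chern number and Kane--Mele index}

Let $d$ be even. Choose Hermitian matrices $\Gamma_1,\dots,\Gamma_{d-1}$ of size $2^{d/2-1}$ with
$\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}$, and let $U$ be the unitary operator in $\HH\otimes\CC^{2^{d/2-1}}$ of multiplication by
\[
U(x)=\frac{x_1\Gamma_1+\dots+x_{d-1}\Gamma_{d-1}+\bi x_d}{|x|},\qquad U(0)=1.
\]
The second tensor factor will be omitted. For $d=2$ we identify $x$ with $x_1+\bi x_2$ and take $U(x)=x/|x|$.
As $U(x+z)-U(x)\to0$ for $x\to\infty$, every norm limit of bounded finite range operators commutes with $U$ modulo compact operators.
For an idempotent $Q$ with the latter property the \emph{Chern number} is
\[
\Ch Q=\ind\big(QU:\ran Q\to\ran Q\big).
\]
For $d=2$ and exponentially local projections this is the Hall conductance \cite{ASS,BES}. For periodic $Q$ with a smooth symbol it equals, up to a sign convention, the integral of the
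Chern character of the Bloch bundle over the Brillouin zone \cite{PLB}. One has $\Ch(1-Q)=-\Ch Q$, because $\ind U=0$. We will use the following invariance:
\begin{itemize}
\item[(I)] if a bounded operator $W$ commutes with $U$ modulo compact operators and maps $\ran Q_1$ bijectively onto $\ran Q_2$, then $\Ch Q_1=\Ch Q_2$.
\end{itemize}
Indeed, $W$ intertwines the two Fredholm operators up to a compact error. In particular, sufficiently close idempotents
have the same Chern number.

A \emph{time reversal} is an operator $\Theta=\bigoplus\Theta_x$ with antiunitary $\Theta_x$ in $\HH_x$ and $\Theta^2=-1$.
For a network with spin-orbit interaction only, i.e. for $s=2$ and traceless $\mathcal A_e$, the map $f\mapsto\bi\sigma_2\overline f$ is a time
reversal commuting with $L$. If $d=2$ and $\Theta P=P\Theta$, the \emph{Kane--Mele index} \cite{KaM} is defined without periodicity by \cite{KK,SB}
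\[
\nu(P)=\dim\ker\big(PU:\ran P\to\ran P\big)\bmod 2 .
\]
For $d=2$ we call $P$ \emph{non-trivial} if $\Ch P\ne0$, or if $P$ commutes with a time reversal and $\nu(P)=1$.

Finally, for idempotents with a compact difference put
\[
[Q_1:Q_2]=\ind\big(Q_2:\ran Q_1\to\ran Q_2\big).
\]
This integer is constant along norm continuous paths, is invariant under simultaneous similarity, and satisfies
$[Q_1:Q_3]=[Q_1:Q_2]+[Q_2:Q_3]$. For $d=2$ one has $\Ch P=[UPU^*:P]$. If $Q_1$ and $Q_2$ commute with an antiunitary
operator of square $-1$, then $[Q_1:Q_2]$ is even, since the kernel and the cokernel have even dimensions by Kramers' argument.

\section{Planar networks}\label{sec-2d}

\subsection{Complex Aharonov--Bohm flux}

Let $d=2$, and let $P$ be a projection satisfying \eqref{eq-exp}. Until the end of the proof of theorem~\ref{thm-rank} the constants depend only on $C_0$ and $\mu$.
We remove the disk $|x|<\ell$, $\ell\ge1$, and thread a complex flux $\varphi$ through the hole. For $x,y\ne0$ put
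$\theta(x,y)=\arg(x/y)\in(-\pi,\pi]$. Then
\begin{equation}\label{eq-angle}
|x-y|\ge\big(|x|+|y|\big)\sin\frac{|\theta(x,y)|}2\ge\big(|x|+|y|\big)\frac{|\theta(x,y)|}{\pi}.
\end{equation}
Let $h=\ell\min(\mu/2,1)/\pi$. For $|\im\varphi|<h$ define operators in $\HH$ by
\[
B(\varphi)(x,y)=\begin{cases}\be^{\bi\varphi\theta(x,y)}P(x,y),&|x|,|y|\ge\ell,\\0,&\text{otherwise},\end{cases}
\qquad Z(\varphi)=B(\varphi)-B(\varphi)^2.
\]
It will be essential that the width of this strip is proportional to $\ell$.

\begin{lemma}\label{lem-flux}
The function $B$ is holomorphic, $\|B(\varphi)\|\le C$, the operators $B(\varphi)-P$ and $Z(\varphi)$ are compact, and
\begin{equation}\label{eq-per}
B(\varphi+1)=UB(\varphi)U^*.
\end{equation}
If $\chi_\ell P(1-\chi_\ell)$ has $r$ singular values greater than $\be^{-\ell}$, then every $Z(\varphi)$ is within distance
$C\be^{-c\ell}$ from an operator of rank at most $12r$.
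\end{lemma}

\begin{proof}
By \eqref{eq-angle},
\begin{equation}\label{eq-phase}
\big|\be^{\bi\varphi\theta(x,y)}\big|\le\be^{\mu|x-y|/4}\quad\text{for } |x|,|y|\ge\ell .
\end{equation}
This gives boundedness and holomorphy. For fixed $x-y$ one has $\theta(x,y)\to0$ as $x\to\infty$, so $B(\varphi)-P$ is compact, and then so is
$Z(\varphi)$. Eq.~\eqref{eq-per} follows from $\be^{\bi\theta(x,y)}=U(x)\overline{U(y)}$.

For $|x|,|y|\ge\ell$ we have
\begin{multline*}
Z(\varphi)(x,y)=\be^{\bi\varphi\theta(x,y)}Z(0)(x,y)\\
+\sum_{|z|\ge\ell}\Big(\be^{\bi\varphi\theta(x,y)}-\be^{\bi\varphi(\theta(x,z)+\theta(z,y))}\Big)P(x,z)P(z,y).
\end{multline*}
A term of the sum is non-zero only if one of $|\theta(x,z)|$, $|\theta(z,y)|$ is at least $\pi/2$. In this case
\eqref{eq-angle} gives $|x|+|y|+|z|\le4(|x-z|+|z-y|)$. By \eqref{eq-exp} and \eqref{eq-phase}, the sum defines an operator of norm at most $C\be^{-c\ell}$.

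Split the first term into $16$ blocks according to the half-open quadrants containing $x$ and $y$. For the four pairs of opposite quadrants
one has $|x-y|\ge(|x|+|y|)/2$. As $\|Z(0)(x,y)\|\le C\be^{-\mu|x-y|/2}$, these blocks have norms at most $C\be^{-c\ell}$.
For each of the other twelve pairs, $\theta(x,y)=\vartheta(x)-\vartheta(y)$ with a function $\vartheta$ taking values in $[0,\pi)$. The block is then
the corresponding block of $Z(0)$ conjugated by $\be^{\bi\varphi\vartheta}$. This conjugation preserves ranks and increases norms at most by the factor $\be^{\pi h}\le\be^\ell$.
Finally, $Z(0)=(1-\chi_\ell)P\chi_\ell P(1-\chi_\ell)$ is within distance $\be^{-2\ell}$ from an operator of rank $r$.
\end{proof}

\subsection{Topological obstruction to gaps}

Let $\lambda_1(\varphi),\lambda_2(\varphi),\dots$ be the eigenvalues of $Z(\varphi)$, counted with algebraic multiplicities, ordered
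by non-increasing modulus and completed by zeros if necessary. Put $\lambda_0=1$. We say that $Z$ \emph{has a gap} on a horizontal line if, for some $j\ge0$,
\begin{equation}\label{eq-gap}
|\lambda_{j+1}(\varphi)|<\min\big(|\lambda_j(\varphi)|,\tfrac14\big)\quad\text{for all $\varphi$ on this line.}
\end{equation}

\begin{lemma}\label{lem-gap}
If $P$ is non-trivial, then $Z$ has no gap on any line $\im\varphi=\eta$, $|\eta|<h$.
\end{lemma}

\begin{proof}
Assume \eqref{eq-gap}. For $\varphi$ on the line choose $\varrho$ strictly between the two sides of \eqref{eq-gap}. Since $\varrho<1/4$, the curve
$|b-b^2|=\varrho$ consists of two disjoint ovals, one around $0$ and one around $1$, and it does not meet $\spec B(\varphi)$.
Let $Q(\varphi)$ be the Riesz idempotent of $B(\varphi)$ for the oval around $1$. It does not depend on the choice of $\varrho$. The functions
$|\lambda_j|$ are continuous, so $\varrho$ can be chosen locally constant and $Q$ is norm continuous. The difference $Q(\varphi)-P$ is compact because $B(\varphi)-P$ is.
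Hence $m:=[Q(\varphi):P]$ is constant on the line. By \eqref{eq-per},
\[
m=[UQ(\varphi)U^*:UPU^*]+[UPU^*:P]=m+\Ch P,
\]
and $\Ch P=0$.

Now let $P$ commute with a time reversal $\Theta$. Then $\Theta B(\varphi)\Theta^{-1}=B(-\overline\varphi)$, and the same holds for $Q$. Thus $Q(\bi\eta)$
commutes with $\Theta$, and $m$ is even. By \eqref{eq-per}, $Q(\frac12+\bi\eta)$ commutes with the antiunitary operator $\Theta'=U\Theta$, whose square is also $-1$.
The conjugation by $\Theta'$ interchanges $P$ and $P'=UPU^*$. Put
\[
S=P+P'-1,\quad T=P-P',\qquad\text{so that}\quad S^2+T^2=1,\quad ST=-TS .
\]
The spectral projection $P_+$ of $S$ for $(0,\infty)$ commutes with $\Theta'$, and $P_+-P$ is compact. Therefore
$[Q(\frac12+\bi\eta):P_+]$ is even, and so is $[P:P_+]$.

Let us compute the last number. The kernel of $P_+:\ran P\to\ran P_+$ consists of the $v$ with $P_+v=0$ and $(S+T)v=v$. The operator $T$ preserves $\ker S$ and interchanges the
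positive and the negative spectral subspaces of $S$. The negative component $v_-$ of $v$ therefore satisfies $Sv_-=v_-$ and vanishes.
So the kernel is $\ker(T-1)=\ran P\cap\ker P'$. A vector $v$ of the cokernel satisfies $P_+v=v$ and $(S+T)v=-v$, whence $Sv=-v$ and $v=0$. Consequently,
\[
[P:P_+]=\dim(\ran P\cap\ker P')=\dim(\ran P'\cap\ker P)=\dim\ker(PU|_{\ran P}),
\]
and $\nu(P)=0$.
\end{proof}

\subsection{Triviality of flat bands}

In the Appendix we show that the eigenvalues of a holomorphic periodic family without gaps cannot decrease too quickly. This
leads to the following estimate.

\begin{thm}\label{thm-rank}
Let $d=2$, and let $P$ be a non-trivial projection satisfying \eqref{eq-exp}. There are $c,\ell_0>0$, depending only on $C_0$ and $\mu$, such that
for all $\ell\ge\ell_0$ the operator $\chi_\ell P(1-\chi_\ell)$ has at least $c\,\ell\log\ell$ singular values greater than $\be^{-\ell}$.
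\end{thm}

\begin{proof}
Let $r$ be the number of these singular values. By lemmas~\ref{lem-flux} and~\ref{lem-gap}, for large $\ell$ proposition~\ref{prop-app} applies to $Z$ with $M=C$,
$\varepsilon=C\be^{-c\ell}$ and $12r$ in place of $r$. It gives $c\ell\le C\be^{Cr/h}$, and $h$ is proportional to $\ell$.
\end{proof}

Comparing this with \eqref{eq-area} we obtain our first main result.

\begin{thm}\label{thm-2d}
Let $d=2$.

{\rm(a)} Let $P$ be the spectral projection of an isolated flat band of a network Hamiltonian $L$ or of a tight-binding Hamiltonian. Then $\Ch P=0$.
If $P$ commutes with a time reversal, then also $\nu(P)=0$.

{\rm(b)} For any $n,R,g>0$ there is $w_0>0$ with the following property. Let $H$ be a tight-binding Hamiltonian in the space \eqref{eq-H}, of range at most $R$,
with $\|H\|\le1$. If an interval $[E,E+w]$ is at a distance at least $g$ from the rest of $\spec H$ and its spectral projection $P$ is
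non-trivial, then $w\ge w_0$.
\end{thm}

\begin{proof}
For networks, (a) follows from proposition~\ref{prop-net} and theorem~\ref{thm-rank}. For tight-binding Hamiltonians it follows from (b).

In (b), the Combes--Thomas estimate gives \eqref{eq-exp} with constants depending only on $R$ and $g$. The operator $X=(1-P)\chi_\ell P$ satisfies
\[
(H-E)X=(1-P)[H,\chi_\ell]P+X(H-E)P .
\]
The first term has rank at most $C_1\ell$ with $C_1=C_1(n,R)$, and the second one has norm at most $w$. On $\ker P$ the inverse of $H-E$ has norm at most $1/g$.
By \eqref{eq-X}, the operator $\chi_\ell P(1-\chi_\ell)$ has at most $2C_1\ell$ singular values greater than $2w/g$.
Fix $\ell\ge\ell_0$ with $c\log\ell>2C_1$. Then theorem~\ref{thm-rank} forces $2w/g>\be^{-\ell}$.
\end{proof}

Bols \cite{Bo} has recently proved that the image of an exponentially local projection in $\ell^2(\ZZ^2,\CC^n)$ with zero Chern number
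has an exponentially localized orthonormal basis. This result, which is not used elsewhere in the paper, shows that planar flat bands
are localized in the sense in which Landau levels are not.

\begin{corol}
The eigenspace of any isolated flat band of a planar network has an orthonormal basis $(f_j)$ such that
$\|f_j(x)\|_{\HH_x}\le C\be^{-c|x-x_j|}$ for some points $x_j$, with $C$ and $c$ independent of $j$.
\end{corol}

Theorem~\ref{thm-rank} also has a meaning for many-body states. Consider the state of free fermions which fill $\ran P$.
Its reduced density matrix on the disk has rank $2^r$, where $r=\rank\chi_\ell P(1-\chi_\ell)$. For a tensor network state on $\ZZ^2$
with bounded bond dimension this rank is at most $\be^{C\ell}$. So no non-trivial free-fermion state with exponentially decaying correlations
is such a tensor network state. In contrast to \cite{DR}, neither the state nor the tensors have to be translation invariant, and the tensors need not be Gaussian.

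\section{Non-trivial flat bands in higher dimensions}\label{sec-4d}

\subsection{A self-similar band}

Let $\GG_d$ be the ring of the series $f(k)=\sum_{x\in\ZZ^d}f_x\be^{2\pi\bi k\cdot x}$ with $|f_x|\le C\be^{-c|x|^2}$, the constants depending on $f$.
By a shift of the integration contour, these are exactly the entire $\ZZ^d$-periodic functions with $|f(k)|\le C\be^{C|\im k|^2}$. Matrices over $\GG_d$
are identified with periodic operators on $\ZZ^d$. The doubling of the unit cell is the unitary operator
\[
J:\ell^2(\ZZ^d,\CC^n)\to\ell^2(\ZZ^d,\CC^{2^dn}),\qquad (Jf)(x)=\big(f(2x+\varepsilon)\big)_{\varepsilon\in\{0,1\}^d}.
\]
We look for a band which reproduces itself under this operation, up to a trivial summand. A matrix is called
elementary if it differs from the identity in one off-diagonal entry.

\begin{prop}\label{prop-self}
For any even $d$ and any $m\in\ZZ$ there exist an idempotent matrix $q$ over $\GG_d$ with $\Ch q=m$, a constant projection $e$, and a finite product $S$ of elementary
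matrices over $\GG_d$ and permutation matrices, such that
\begin{equation}\label{eq-self}
JqJ^*=S\,(q\oplus e)\,S^{-1}.
\end{equation}
\end{prop}

\begin{proof}
Let first $d=2$ and $\GG=\GG_2$. In $\CC^2$ we use the coordinates $w=k_1+\bi k_2$, $v=k_1-\bi k_2$, so that $k\cdot k=wv$.
Let $\FF$ be the ring of the entire functions with $|g(v)|\le C\be^{C|v|^2}$, and let $I$ be the kernel of the
restriction map $\GG\to\FF$, $f\mapsto f|_{w=0}$. Denote by $\sigma$ the Weierstrass function of the lattice $\ZZ+\bi\ZZ$. It vanishes on this
lattice, $\sigma'(0)=1$, and $|\sigma(w)|\le C\be^{C|w|^2}$. Write
\[
\langle G\rangle(k)=\sum_{x\in\ZZ^2}G(k-x)\,\be^{-A(k-x)\cdot(k-x)}.
\]
If $G$ is entire, $|G(k)|\le C\be^{C|k|^2}$, and $A$ is large enough, then $\langle G\rangle\in\GG$.
The restriction of $\langle g(v)\sigma(w)/w\rangle$ to $w=0$ is $g$, since only the term with $x=0$ survives. So we have an exact sequence of $\GG$-modules
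\begin{equation}\label{eq-seq}
0\to I\to\GG\to\FF\to0.
\end{equation}

Put $a=\langle\sigma(w)^2/w\rangle$ and $b=\langle1/w\rangle$. Near $w=0$ one has $a=w+O(w^2)$ and $b=1/w+O(1)$. The function $b$ is only meromorphic.
However, for $f\in I$ the quotient $f/w$ is entire and, by the maximum principle in $w$, bounded by $C\be^{C|\im k|^2}$; hence $bf=\langle f/w\rangle\in\GG$.
As $a\in I$ and $1-ab\in I$, the matrix
\[
p=\begin{pmatrix}b\\1\end{pmatrix}\begin{pmatrix}a&\ 1-ab\end{pmatrix}
\]
has entries in $\GG$. It is idempotent, and $f\mapsto(bf,f)$ is an isomorphism of $I$ onto $p\GG^2$. Over the real torus the line
bundle $\ran p(k)$ is spanned by $(b,1)$ for $k\ne0$ and by $w\,(b,1)$ near $k=0$. Its first Chern number is therefore $\pm1$.

For a $\GG_d$-module $M$ let $\beta M$ be the same group, on which $f$ acts as $f(2\,\cdot)$ did. The module $\beta\GG_d$ is free with the
basis $\be^{2\pi\bi k\cdot\varepsilon}$, $\varepsilon\in\{0,1\}^d$, and $\beta$ sends the image of an idempotent matrix $q$ to the image of $JqJ^*$.
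The line $w=0$ is invariant under dilations, so $g\mapsto g(2\,\cdot)$ is an isomorphism $\FF\to\beta\FF$. Applying $\beta$ to \eqref{eq-seq} we get an exact
sequence $0\to\beta I\to\GG^4\to\FF\to0$. By Schanuel's lemma, $\beta I\oplus\GG\cong I\oplus\GG^4$. In other words, the class
$\xi=[p]-1\in K_0(\GG_2)$ satisfies $\beta\xi=\xi$.

For any even $d$ take the tensor product of $d/2$ copies of $\xi$ in separate pairs of variables. This class in $K_0(\GG_d)$ is again fixed by $\beta$, and the integral of its Chern character
is $\pm1$. A suitable multiple of it has the form $[q]-t$ with $t\in\ZZ$ and an idempotent $q$ satisfying $\Ch q=m$. Then $[JqJ^*]-[q]\in\ZZ$, so $JqJ^*$ and $q$ have
isomorphic images after unit blocks are added to them. After adding zero blocks they are conjugate by an invertible matrix $g$. After adding more zero blocks they are conjugate by $g\oplus g^{-1}$,
which is a product of elementary matrices by Whitehead's lemma; see \cite[sections 1.2 and 2.1]{Ro} for these two facts.
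Thus, for large $u$, the matrix $JqJ^*\oplus1_u\oplus0_u$ is conjugate in the required way to $q\oplus e_0$ with a constant diagonal projection $e_0$.
Now replace $q$ by $q\oplus1_u\oplus0_u$. The doubling turns $1_u\oplus0_u$ into $2^d$ copies of itself. We use one copy for the conjugation, a second one to
complete $q$, and include the others in $e$.
\end{proof}

\subsection{Hierarchical truncation}

Fix $q$, of size $n$, and $S$ as in proposition~\ref{prop-self}. We iterate \eqref{eq-self}, truncating $S$ at a larger range at each stage. Let $\rho\ge3$ be a large parameter, and let
\[
R_j=\rho\,2^j\qquad\text{or}\qquad R_j=\rho\,2^j/(j+1)^2,\qquad j\ge0.
\]
The second choice is used only in proposition~\ref{prop-sharp}. The constants below do not depend on $j$ and $\rho$ until $\rho$ is fixed.

Let $S_j$ be obtained from $S$ by dropping the Fourier coefficients with $|x|>R_j$ in each elementary factor. The truncated factors are still elementary, so
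both $S_j$ and $S_j^{-1}$ have range at most $CR_j$, and $\|S_j^{\pm1}-S^{\pm1}\|\le C\be^{-cR_j^2}$. For operators $X$ in $\ell^2(\ZZ^d,\CC^n)$ put
\[
\TT_j(X)=J^*S_j(X\oplus e)S_j^{-1}J .
\]
This map preserves idempotents, and $\TT_j(X)-\TT_j(Y)=B_j(X-Y)A_j$. Here $A_jJ^*$ is the first block row of $S_j^{-1}$ and $JB_j$ is the first block
column of $S_j$; in particular, $\|A_j\|,\|B_j\|\le C$.

Put $q_0=0$, and for $j\ge1$ let $q_j$ be the truncation of $q$ at the range $R_j$. The operators $\Delta_j=\TT_j(q_{j+1})-q_j$ have range at most $CR_j$, the operators
$J\Delta_jJ^*$ are periodic, and by \eqref{eq-self}
\begin{equation}\label{eq-Delta}
\|\Delta_0-q\|\le C\be^{-cR_0^2},\qquad\|\Delta_j\|\le C\be^{-cR_j^2},\quad j\ge1 .
\end{equation}
Define
\begin{equation}\label{eq-Q}
Q_j=q_j+\sum_{i\ge j}B_j\cdots B_{i-1}\,\Delta_i\,A_{i-1}\cdots A_j,\qquad Q=Q_0,
\end{equation}
where the term with $i=j$ is $\Delta_j$.

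\begin{lemma}\label{lem-Q}
The operator $Q$ is an idempotent, and $\Ch Q=\Ch q$ for large $\rho$.
\end{lemma}

\begin{proof}
By \eqref{eq-Delta} the series converge in norm, $\|Q_j-q\|\le C\be^{-cR_j^2}$, and $Q_j=\TT_j(Q_{j+1})$. Hence $Q$ differs from the
idempotent $\TT_0\cdots\TT_{j-1}(q)$ by at most $C^j\be^{-cR_j^2}$, which tends to $0$. Moreover, $Q$ is a norm limit of finite range operators, and $\|Q-q\|\to0$ as $\rho\to\infty$.
\end{proof}

In the plane this construction shows that theorem~\ref{thm-rank} is sharp.

\begin{prop}\label{prop-sharp}
For $d=2$ there is an exponentially local projection $P$ with $\Ch P=1$ and $\rank\chi_\ell P(1-\chi_\ell)=O(\ell\log\ell)$.
There is also a projection with $\Ch P=1$ for which this rank is $O(\ell)$ and
$\|P(x,y)\|\le C\be^{-\omega(|x-y|)}$ with $\omega(r)=r/\log^2(r+\be^2)$.
\end{prop}

\begin{proof}
Take $m=1$, and let $P=Q(Q+Q^*-1)^{-1}$ be the projection onto $\ran Q$. By (I), $\Ch P=1$. For the first assertion we use the first choice of $R_j$ and
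$\omega(r)=\mu r$ with a small $\mu$; for the second one we use the second choice. In both cases $\omega$ is increasing and subadditive, so
$\|X\|_\omega=\sum_z\be^{\omega(|z|)}\sup_x\|X(x+z,x)\|$ is a Banach algebra norm. The operator $(q+q^*-1)^{-1}$ has a real analytic symbol and belongs to this algebra.
The $i$th term of $Q$ has range at most $C2^iR_i$, and $\omega(C2^iR_i)\le CR_i^2/\rho$. Hence \eqref{eq-Delta} gives $\|Q-q\|_\omega\to0$ as $\rho\to\infty$.
Fix $\rho$ large; then $\|P\|_\omega<\infty$ by the Neumann series.

Let $\chi^{j}=\chi_{2^{-j}\ell}$ and $r_j=\rank[Q_j,\chi^j]$. The operator $\chi^jJ^*S_j-J^*S_j\chi^{j+1}$ involves only the sites within distance $CR_j$ from the circle of radius $2^{-j}\ell$.
From $Q_j=\TT_j(Q_{j+1})$ we get $r_j\le r_{j+1}+CR_j(2^{-j}\ell+R_j)$. Choose $i$ with $4^i\le\ell<4^{i+1}$. Then $r_i\le2\rank\chi^i\le C\ell$, and
\[
r_0\le C\ell\Big(1+\sum_{j<i}2^{-j}R_j\Big).
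\]
This is $O(\ell\log\ell)$ in the first case and $O(\ell)$ in the second one. It remains to use $(1-P)\chi_\ell P=(1-P)[\chi_\ell,Q]P$ and \eqref{eq-X}.
\end{proof}

\subsection{Reduction to finite range}

From now on $d\ge4$ and $R_j=\rho2^j$. The idempotent $Q$ has infinite range. We are going to compute it by a circuit whose wires fit into the lattice.

A \emph{step} is an operator $\ell^2(\ZZ^d,\CC^u)\to\ell^2(\ZZ^d,\CC^{u'})$ which translates some of the components by one and the same
unit coordinate vector, or by its negative, and then multiplies by a matrix depending on the site.

\begin{lemma}\label{lem-steps}
A periodic operator $X$ of range at most $R\ge1$ with $\|X\|\le1$ is a product of at most $CR$ steps, each of norm at most $C$ and with at most $C$ components.
Here $C$ depends only on $d$ and on the matrix size of $X$.
\end{lemma}

\begin{proof}
We may assume that $R$ is an integer. Divide $\ZZ^d$ into cubes of side $R$, and divide the cubes into $3^d$ families so that in each family the concentric cubes of side $3R$
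tile $\ZZ^d$. The families are processed simultaneously in separate components, and the results are added at the end.
On functions supported in a small cube, $X$ coincides with a cyclic convolution on the large cube. It equals $F^*MF$, where $F$ is the
discrete Fourier transform on the large cube and $M$ is the multiplication by the values of the symbol of $X$, so that $\|M\|\le1$.

The transform $F$ is a product of $d$ one-dimensional transforms. By Givens elimination, any unitary $N\times N$ matrix is a product of
at most $2N$ unitary matrices, each of which is a direct sum of blocks acting on one coordinate or on two adjacent coordinates \cite{RZBB}. Each of the resulting factors is
a product of three steps: make three copies of the function, translate two of them in opposite directions, and take a linear combination.
\end{proof}

A \emph{layer} is a space $\ell^2(Y)$ in which every element of $Y$, called a node, has a position in $\ZZ^d$. A \emph{move} is an operator between two
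layers which connects only nodes whose positions differ by at most $1$ in each coordinate. A \emph{chain} is a finite sequence of
consecutive moves. Let $\gamma=(0,1,2,0,\dots,0)\in\ZZ^d$, and let $\KK_j$ be the layer $\ell^2(\ZZ^d,\CC^n)$ in which the nodes over $x$ have the position $2^j(4x+\gamma)$.
Put $\delta_0=C$ and $\delta_j=C\be^{-cR_j^2}$ for $j\ge1$, so that $\|\Delta_j\|\le\delta_j$.

\begin{lemma}\label{lem-wires}
Each of the operators
\[
A_j:\KK_j\to\KK_{j+1},\qquad B_j:\KK_{j+1}\to\KK_j,\qquad\Delta_j/\delta_j:\KK_j\to\KK_j
\]
is the product of a chain of at most $C\rho4^j$ moves of norm at most $C$. The chains can be chosen so that, in all their layers and for all $j\ge0$ together,
at most $C\rho$ nodes share a position.
\end{lemma}

\begin{proof}
Let $\Omega_j$ be the set of the $y\in\ZZ^d$ for which at least one of $y_2-y_1$, $y_3-y_2$, $y_3-y_1$ is an odd multiple of $2^j$ or of $2^{j+1}$.
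Each point belongs to at most six of these sets. For $t\in\ZZ$ consider the points
\begin{equation}\label{eq-pos}
2^j(4x+\gamma)+(t,\dots,t),\qquad x\in\ZZ^d .
\end{equation}
At such a point all three differences have the stated form. Changing one coordinate leaves one of the differences unchanged, so every coordinate line through the point lies in $\Omega_j$.

Suppose that the values of a function are stored at the points \eqref{eq-pos}; we call this level $j$ and shift $t$. A step is then performed in $2^{j+2}+1$ moves. The translated components travel along
the coordinate line to the neighbouring point \eqref{eq-pos}. The other components travel half of the way and return. The last move
applies the matrix and may change $t$ by $\pm1$. All nodes used for this step lie in $\Omega_j$, and at most $C$ of them share a position.

The operator $J$ consists of a bounded number of steps at level $j$ and shift $0$, followed by the restriction to the sites $2x$. After that we
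carry the data from $2^j(8x+\gamma)$ to $2^{j+1}(4x+\gamma)$, first along the second and then along the third coordinate axis.
These two segments lie in $\Omega_j$ and $\Omega_{j+1}$ respectively. So $J$, and by reversal $J^*$, is a chain of at most $C2^j$ moves with at most $C$ nodes at each position.

Each of the three operators in the statement is a product of $J$ or $J^*$, or both, with a periodic operator of range at most $CR_j$ and norm at most $C$. By lemma~\ref{lem-steps}, the latter is a product of at most
$C\rho2^j$ steps.We perform them at level $j+1$ and let the shift $t$ run back and forth between $0$ and $2^j$, adding identity steps to finish at $t=0$.
Each value of $t$ is used at most $C\rho$ times. For a given direction, the coordinate lines belonging to different values of $t$ are disjoint.
Hence the three chains have at most $C\rho$ nodes at each position. All these positions lie in $\Omega_j\cup\Omega_{j+1}$, which bounds the sum over $j$.
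\end{proof}

Wires of unbounded length would normally close the spectral gap. To prevent this we damp the signal at every move. The $j$th term of $Q$ then loses a factor
$\be^{-C\rho4^j}$. We can afford this because the Gaussian decay makes that term as small as $\be^{-c\rho^24^j}$.

\begin{thm}\label{thm-4d}
For every even $d\ge4$ and every integer $m\ne0$ there is a tight-binding Hamiltonian on $\ZZ^d$ for which $0$ is an isolated flat band with
Chern number $m$.
\end{thm}

\begin{proof}
Take $q$ with $\Ch q=-m$. For each $j\ge0$ take two copies $\KK_j^{\rm in}$, $\KK_j^{\rm out}$ of $\KK_j$, and connect them by the chains of lemma~\ref{lem-wires}:
\[
\KK^{\rm in}_j\xrightarrow{\ A_j\ }\KK^{\rm in}_{j+1},\qquad
\KK^{\rm in}_j\xrightarrow{\ \Delta_j/\delta_j\ }\KK^{\rm out}_j,\qquad
\KK^{\rm out}_{j+1}\xrightarrow{\ B_j\ }\KK^{\rm out}_j .
\]
By the same lemma, the direct sum $\HH$ of all layers, including the intermediate ones, has the form \eqref{eq-H}. Each layer has at most two incoming and two outgoing moves.
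The directed paths from $\KK^{\rm in}_0$ to $\KK^{\rm out}_0$ are labelled by the level $j$ at which they cross over. The $j$th path consists of $L_j\le C\rho4^j$ moves.

Let $C_1\ge1$ bound the norms of all moves, and put $\tau=1/(4C_1)$. This number does not depend on $\rho$. We can therefore fix $\rho$ so large that lemma~\ref{lem-Q} applies and
\[
\kappa^{-1}:=\sup_j\,\delta_j\tau^{-L_j}<\infty .
\]
Multiply each move by $\tau$. In addition, multiply the first move of the chain $\KK_j^{\rm in}\to\KK_j^{\rm out}$ by $\kappa\delta_j\tau^{-L_j}\le1$. Let $N$ be the operator in $\HH$ whose blocks
are these modified moves. It has finite range, and $\|N\|\le1/2$ by the Schur test.
Denote by $\Pi_{\rm in}$ and $\Pi_{\rm out}$ the projections onto $\KK_0^{\rm in}$ and $\KK_0^{\rm out}$. Summing the Neumann series over the paths and using \eqref{eq-Q} we obtain
\[
\Pi_{\rm out}(1-N)^{-1}\Pi_{\rm in}=\kappa\,Q .
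\]
Consider the finite range operator
\[
D:\HH\to(\HH\ominus\KK^{\rm in}_0)\oplus\KK^{\rm out}_0,\qquad D\psi=\big((1-\Pi_{\rm in})(1-N)\psi,\ \Pi_{\rm out}\psi\big).
\]
Write $\psi=(1-N)^{-1}(\phi+\phi')$ with $\phi\in\KK_0^{\rm in}$ and $\phi'\perp\KK_0^{\rm in}$. Then
\[
D\psi=\big(\phi',\ \kappa Q\phi+\Pi_{\rm out}(1-N)^{-1}\phi'\big).
\]
Since $Q$ is an idempotent, the image of $D$ is closed, and $\ker D=(1-N)^{-1}\ran(1-Q)$. So the tight-binding Hamiltonian $H=D^*D$ has no spectrum in some interval $(0,g)$.
By (I) with $W=(1-N)^{-1}$, the projection onto $\ker H$ has the same Chern number as the idempotent $1-Q$ in $\KK_0^{\rm in}$. As $U(4x+\gamma)-U(x)\to0$ for $x\to\infty$, this number equals
$-\Ch Q=m$.
\end{proof}

The role of the dimension is visible in lemma~\ref{lem-wires}: the $j$th level needs about $\rho\,2^{(2-d)j}$ nodes per unit volume. For $d=2$ all levels contribute equally,
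and this is the logarithm of theorem~\ref{thm-rank}.

\subsection{Magnetic field induced non-trivial flat band}

The lack of periodicity can be put entirely into the magnetic field.

\begin{corol}
For every even $d\ge4$ and every integer $m\ne0$ there is a periodic network in dimension $d$ with $l_e=1$, $V_e=0$, $\epsilon(\alpha)=0$ and $s=1$, such that for suitable constant
magnetic potentials $\mathcal A_e\in[0,2\pi)$ the energy $\pi^2/4$ is an isolated flat band of $L$ with Chern number $m$.
\end{corol}

\begin{proof}
Take $H$ from theorem~\ref{thm-4d}. Adding an identity block and rescaling, we may assume that it acts in $\ell^2(\ZZ^d\times\{1,\dots,n\})$, has range at most $R$, and $\|H\|\le1$.
Use $\ZZ^d\times\{1,\dots,n\}$ as the vertex set. Join any two distinct vertices at a distance at most $R$ by two edges, and attach a loop to each vertex. All vertices have the same degree $\deg$.
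The magnetic adjacency operator of this graph has off-diagonal entries of the form $\be^{\bi\mathcal A_e}+\be^{\bi\mathcal A_{e'}}$ and diagonal entries $2\cos\mathcal A_e$. Hence the
potentials can be chosen so that it equals $H$.

By the correspondence between quantum graphs and discrete Hamiltonians \cite{P2}, \cite[proposition~5]{P1}, for $0<k<\pi$ one has $k^2\in\spec L$ iff $\deg\cdot\cos k\in\spec H$. So $\pi^2/4$ is
isolated in $\spec L$. Its eigenspace is the image of $\ker H$ under the map which extends vertex values to the edges as solutions of the differential equation. This map is bounded, injective and
of finite range, and the intertwining argument of (I) shows that it preserves the Chern number.
\end{proof}

\section{Appendix. Eigenvalues of holomorphic periodic families}

This section contains the function-theoretic estimate used for theorem~\ref{thm-rank}. Gaps are understood in the sense of \eqref{eq-gap}.

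\begin{prop}\label{prop-app}
There are absolute constants $C$ and $h_0$ with the following property. Let $h\ge h_0$, and let $Z(\varphi)$, $|\im\varphi|<h$, be a holomorphic family of compact operators such that
$\|Z(\varphi)\|\le M$ with $M\ge1$, and $Z(\varphi+1)$ is similar to $Z(\varphi)$. Assume that $Z$ has no gap on any horizontal line, and that every $Z(\varphi)$ is within distance
$\varepsilon\in(0,M]$ from an operator of rank at most $r$. Then
\[
\log\frac M\varepsilon\le C\,\be^{Cr/h}\log4M .
\]
\end{prop}

The proof uses the fact that a periodic subharmonic function in a wide strip is almost constant on most horizontal lines. We write $\osc_\eta u$ for the difference between the
supremum and the infimum of $u$ on the line $\im\varphi=\eta$.

\begin{lemma}\label{lem-osc}
Let $h\ge1$, and let $u\le0$, $u\not\equiv-\infty$, be subharmonic and $1$-periodic in $|\im\varphi|<h$. Let $F$ be the mean value of $-u$ over the rectangle
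$[0,1]\times[-h/4,h/4]$. Then, with an absolute constant $C$,
\[
\frac2h\int_{-h/4}^{h/4}\osc_\eta u\;\bd\eta\le\frac{CF}{h^2}.
\]
\end{lemma}

\begin{proof}
The function $m(\eta)=-\int_0^1u(t+\bi\eta)\,\bd t$ is non-negative and concave on $(-h,h)$. Hence $m\le2m(0)$ everywhere and $m\ge\frac34m(0)$ on $[-h/4,h/4]$.
It follows that $m\le3F$, and that $|m'|\le6F/h$ on $[-h/2,h/2]$. Let $\nu$ be the restriction of the Riesz measure $(2\pi)^{-1}\Delta u$ to $[0,1)\times(-h/2,h/2)$.
Its mass is at most $(2\pi)^{-1}\cdot12F/h\le2F/h$. In the strip $|\im\varphi|<h/2$ we have
\[
u=u_1+u_2,\qquad u_1(\varphi)=\int\log|\sin\pi(\varphi-\zeta)|\,\bd\nu(\zeta),
\]
with a harmonic periodic function $u_2$. The oscillation of $\log|\sin\pi\varphi|$ on the line $\im\varphi=\eta$ is $\log\coth\pi|\eta|$, which is integrable over $\RR$. Therefore
$\int\osc_\eta u_1\,\bd\eta\le CF/h$.

On horizontal lines, the Fourier coefficients of $\log|\sin\pi\varphi|$ with numbers $k\ne0$ are at most $1/2$ in modulus, and those of $u$ are at most $3F$.
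So $|\widehat u_2(k,\eta)|\le4F$ for $k\ne0$ and $|\eta|<h/2$. These coefficients are linear combinations of $\be^{\pm2\pi k\eta}$. Consequently,
$|\widehat u_2(k,\eta)|\le8F\be^{-\pi|k|h/2}$ for $|\eta|\le h/4$, and for such $\eta$ we get $\osc_\eta u_2\le CF\be^{-\pi h/2}$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-app}]
Put
\[
\kappa=\log4M,\qquad a_j=\log\frac M{|\lambda_j|},\qquad u_j=-(a_1+\dots+a_j),\qquad u_0=0 .
\]
The function $u_j\le0$ is the logarithm of the spectral radius of the $j$th exterior power of $Z/M$. It is periodic, and it is subharmonic by Vesentini's theorem, which asserts this
for the logarithm of the spectral radius of any holomorphic operator function \cite[theorem~3.4.7]{Au}.

The absence of gaps means that for every $j\ge0$ every horizontal line contains a point at which
\begin{equation}\label{eq-nogap}
a_{j+1}\le\max(a_j,\kappa).
\end{equation}
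If $u_j\not\equiv-\infty$, then by lemma~\ref{lem-osc} the function $a_j$ is bounded on some line, and \eqref{eq-nogap} shows that $u_{j+1}\not\equiv-\infty$.
Thus the lemma applies to all $u_j$. Denote the corresponding mean values by $F_j$.

On almost every line with $|\eta|\le h/4$ we obtain from \eqref{eq-nogap} that $\sup a_{j+1}\le\max(\sup a_j,\kappa)+\osc_\eta a_{j+1}$. Since $a_0\le\kappa$, induction gives
\[
\sup a_j\le\kappa+\sum_{i=1}^j\osc_\eta a_i\le\kappa+2\sum_{i=1}^j\osc_\eta u_i .
\]
Averaging over $\eta$ and using lemma~\ref{lem-osc} we arrive at
\[
F_j-F_{j-1}\le\kappa+\delta^2\sum_{i=1}^jF_i,\qquad\delta=\frac Ch .
\]
Choose $h_0$ so that $\delta\le1/2$. The numbers $G_j=F_j+\delta\sum_{i\le j}F_i+\kappa/\delta$ satisfy $G_j-G_{j-1}\le\delta G_j$. Therefore
\begin{equation}\label{eq-F}
F_j\le G_j\le\frac\kappa\delta\,\be^{2\delta j}.
\end{equation}
On the other hand, by Weyl's inequality the product $|\lambda_1\cdots\lambda_j|$ does not exceed the product of the $j$ largest singular values. For $j\ge r$ this gives
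$F_j\ge(j-r)\log(M/\varepsilon)$. It remains to compare the last estimate with \eqref{eq-F} for $j=r+\lceil h\rceil$.
\end{proof}

\end{document}
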